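\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Global Solvability of Quasilinear Backward Stochastic PDE Systems and of Coupled FBSDEs with Random Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
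\maketitle

\begin{abstract}
We study systems of backward stochastic partial differential equations (BSPDEs) whose leading coefficients depend on the unknown and whose lower-order terms may be quadratic in its gradient. They include the decoupling equations of coupled forward-backward SDEs (FBSDEs) and the stochastic Hamilton-Jacobi-Bellman systems of nonzero-sum games. In the super-parabolic case we prove an a priori bound on the gradient. No smallness or monotonicity is assumed, and the coefficients are only measurable in $(\omega,t)$. Existence and uniqueness follow on every time interval and in all dimensions. This extends to random coefficients the theorems of Ma, Protter and Yong, of Delarue, and of Bensoussan and Frehse.
\end{abstract}

\section{Introduction}

Fix $T\in(0,\infty)$ and a complete probability space $(\Omega,\sF,\bP)$ carrying a Wiener process $W=(\tilde W,\bar W)$, whose two parts have dimensions $m_0$ and $m_1$. Write $\{\sF_t\}$ and $\{\tilde\sF_t\}$ for the augmented filtrations of $W$ and $\tilde W$. We study the following system for $u=(u^1,\dots,u^n)$ on $[0,T]\times\bR^d$:
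\begin{equation}\label{BSPDE}
\left\{\begin{aligned}
-du^i&=\Big[\tr\Big(\tfrac12\sigma\sigma'D^2u^i+\tilde\sigma D\psi^i\Big)+Du^i\,b(t,x,u,\zeta)+f^i(t,x,u,\zeta)\Big]dt-\psi^i\,d\tilde W_t,\\
u(T,x)&=G(x).
\end{aligned}\right.
\end{equation}
Here $\sigma=(\tilde\sigma,\bar\sigma)$ is evaluated at $(t,x,u)$, and $\zeta=(\psi+Du\,\tilde\sigma,\,Du\,\bar\sigma)$. The coefficients may depend on the path of $\tilde W$ in any adapted way, and $\bar\sigma\bar\sigma'$ is uniformly positive definite. This is the usual super-parabolic setting, called partially non-Markovian in \cite{Qiu14}. Through the relation $Y_s=u(s,X_s)$, system \eqref{BSPDE} decouples the FBSDE
\begin{equation}\label{FBSDE}
\left\{\begin{aligned}
dX_s&=b(s,X_s,Y_s,Z_s)\,ds+\sigma(s,X_s,Y_s)\,dW_s,& X_t&=\xi,\\
-dY_s&=f(s,X_s,Y_s,Z_s)\,ds-Z_s\,dW_s,& Y_T&=G(X_T).
\end{aligned}\right.
\end{equation}

The leading terms of a BSPDE become nonlinear in two ways. One is through a control, as in the stochastic Hamilton-Jacobi-Bellman (HJB) equation of Peng \cite{Peng92}. For that equation Qiu constructed weak solutions in a model case \cite{Qiu14} and recently proved existence and uniqueness of viscosity solutions \cite{Qiu26}. Both theories rest on comparison with a single value function. The other way is through the solution itself, as in \eqref{BSPDE}. Such equations arise in the program of Ma and Yong \cite{MaYong} to extend the four step scheme to random coefficients. Systems of the form \eqref{BSPDE} also describe Nash equilibria. They have no comparison principle.

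For deterministic coefficients the theory is classical. Ma, Protter and Yong \cite{MPY} solved \eqref{FBSDE} on any interval using the estimates of \cite{LSU}, and Delarue \cite{Delarue} weakened the hypotheses to Lipschitz continuity. Quadratic systems from game theory were solved by Bensoussan and Frehse \cite{BF}; see also Xing and \v Zitkovi\'c \cite{XZ} and, for $\sigma$ depending on $y$, Jackson \cite{Jackson}. These works rely on H\"older estimates for parabolic equations. The term $\tilde\sigma D\psi$ prevents us from applying such estimates for each fixed $\omega$, and a random shift of $x$ no longer removes this term once $\tilde\sigma$ depends on $(x,u)$.

For random coefficients, \eqref{FBSDE} is known to be solvable on short intervals \cite{Antonelli}, under monotonicity conditions \cite{HuPeng,PengWu}, and under structural conditions in the scalar case \cite{MWZZ,MYZ}. Non-Markovian quadratic systems have been solved for special generators \cite{HuTang,JZ}, and in general they may have no solution \cite{FR}. On the analytic side, Qiu and Tang \cite{QiuTang} proved local boundedness for quasilinear BSPDEs in divergence form. The recent Schauder estimates of Li, Tang and Ye \cite{LTY} for linear BSPDEs require $\tilde\sigma\in C^{1+\alpha}$, which is more than the bound we seek for $u$. As far as we know, global solvability of \eqref{BSPDE} and \eqref{FBSDE} under super-parabolicity, without monotonicity or smallness, has remained open even for $d=n=1$ and Lipschitz coefficients.

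We prove it for all $d$ and $n$. The main results are Theorem \ref{thm-FBSDE} for the FBSDE and Theorem \ref{thm-BSPDE} for the BSPDE. They allow quadratic growth of Bensoussan--Frehse type in $Du$, and so they give feedback Nash equilibria for games with random coefficients and quadratic control costs.

The main step is a uniform modulus of continuity for $u$, and the idea is as follows. Start two solutions of \eqref{FBSDE} at nearby points. Their backward components have bounded energy, so both are almost constant on some dyadic time window. On that window each forward component has almost frozen coefficients, and an explicit kernel shows that it meets every large random set. Hence $u$ is close to each of the two constants on most of one ball, and the constants nearly agree. The kernel is that of Landis \cite{Landis} for equations of Cordes type. We multiply it by the square of a conditional probability, which absorbs the interaction with $\tilde W$. The choice of a scale with small energy is familiar from the regularity theory of systems \cite{Struwe}. A shift of $\bar W$ in the manner of Bismut \cite{Bismut} then turns the modulus into a Lipschitz bound.

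Section 2 contains the assumptions. The modulus of continuity is obtained in Section 3 and the main theorems in Section 4. Section 5 discusses the limits of the result, and two appendices collect the standard facts that we use.

\section{Preliminaries}

Norms of vectors and matrices are Euclidean, and a prime denotes transposition. A matrix $z\in\bR^{n\times(m_0+m_1)}$ is split as $(\tilde z,\bar z)$, and $z^i$ is its $i$-th row. For a matrix $z$ with $n$ rows put
\[
q_i(z)=|z^i||z|+\sum_{j<i}|z^j|^2 .
\]
We write $\bar\sigma^+=\bar\sigma'(\bar\sigma\bar\sigma')^{-1}$. The symbols $E_t$ and $\bP_t$ denote conditioning on $\sF_t$, and $\tilde\sP$ is the predictable $\sigma$-algebra of $\{\tilde\sF_t\}$. For a Banach space $V$, $\cS^2(V)$ consists of the continuous adapted processes with $E\sup_t\|\cdot\|_V^2<\infty$, and $\cL^2(V)$ of the predictable ones with $E\int\|\cdot\|_V^2\,dt<\infty$. A solution of \eqref{FBSDE} is a triple $(X,Y,Z)\in\cS^2\times\cS^2\times\cL^2$.

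The following assumptions are in force throughout. The constants $L\ge1$ and $\kappa>0$ are deterministic.

\medskip\noindent
$(\cA1)$ \emph{The functions $b,\sigma,f$ are $\tilde\sP\otimes$Borel measurable, and $G$ is $\tilde\sF_T\otimes$Borel measurable. We have $|G|\le L$, $|\sigma|\le L$ and $\bar\sigma\bar\sigma'\ge\kappa I$. Moreover $G$ is $L$-Lipschitz in $x$, and $\sigma$ is $L$-Lipschitz in each of $x$ and $y$.}

\medskip\noindent
$(\cA2)$ \emph{We have $|b|\le L(1+|z|)$ and $|f^i|\le L(1+|y|+|z|+q_i(\bar z))$. With $p=1+|\bar z_1|+|\bar z_2|$,}
\begin{align*}
|b(t,x_1,y_1,z_1)-b(t,x_2,y_2,z_2)|&\le L\big(p|x_1-x_2|+p|y_1-y_2|+|z_1-z_2|\big),\\
|f(t,x_1,y_1,z_1)-f(t,x_2,y_2,z_2)|&\le Lp\big(p|x_1-x_2|+p|y_1-y_2|+|z_1-z_2|\big).
\end{align*}

\noindent
$(\cA3)$ \emph{Either} (a) \emph{$|f|\le L(1+|y|+|z|)$, or} (b) \emph{there are $a_1,\dots,a_J\in\bR^n$ such that $\max_ja_j'y\ge|y|$ for all $y$, and $a_j'f\le L(1+|y|+|a_j'z|^2)$ for all $j$.}

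\begin{rmk}
The bound on $f^i$ is the structure condition of \cite{BF}, and $(\cA3)$(b) is the boundedness condition of \cite{XZ}. For $n=1$, (b) follows from $(\cA2)$ after enlarging $L$. The assumptions on $f$ also hold whenever $f$ is Lipschitz and $f(t,x,0,0)$ is bounded. In that case $Y$ has a bound that does not involve $b$ or $\sigma$. Truncating $y$ in these two coefficients, we may then let them grow linearly in $y$, as in \cite{Delarue}.
\end{rmk}

Constants $C$ depend only on the \emph{data}: the dimensions, $T$, $L$, $\kappa$ and the vectors $a_j$.

\begin{defn}
The interval $[t_0,T]$ is \emph{regular} if there is a bounded $\tilde\sP\otimes$Borel measurable field $u$ on $[t_0,T]\times\bR^d$, Lipschitz in $x$ with a deterministic constant, with the following property. For each $t\in[t_0,T]$ and $\xi\in L^2(\sF_t)$, FBSDE \eqref{FBSDE} has a solution such that $\bar Z$ is bounded and $Y_s=u(s,X_s)$ a.s.\ for every $s$.
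\end{defn}

We call $u$ the decoupling field. Let $K_*$ be the least number in $[1,\infty)$ such that $u(t,\cdot)$ is a.s.\ $K_*$-Lipschitz for every $t\in[t_0,T]$. Our aim is to bound $K_*$ by the data. We first note that a Lipschitz constant of $u$ controls $\bar Z$.

\begin{lem}\label{lem-Z}
Let $(X,Y,Z)$ satisfy \eqref{FBSDE}, with drift terms in $\cL^2$ and $|\sigma|\le L$. If $Y_s=u(s,X_s)$, where $u$ is $\{\tilde\sF_t\}$-adapted and $K$-Lipschitz in $x$, then $|\bar Z|\le LK$ a.e.
\end{lem}

\begin{proof}
For $r<s$, the increment $\Delta=\bar W_s-\bar W_r$ is independent of $\sF_r\vee\tilde\sF_s$, so $E_r[u(s,X_r)\Delta']=0$. Hence
\[
E_r\int_r^s\bar Z\,dv=E_r\Big[\Big(u(s,X_s)-u(s,X_r)+\int_r^sf\,dv\Big)\Delta'\Big].
\]
By Bessel's inequality,
\[
\Big|\frac1{s-r}E_r\int_r^s\bar Z\,dv\Big|\le LK+(K+1)\Big(E_r\int_r^s(|b|^2+|f|^2)\,dv\Big)^{1/2}.
\]
Apply this on the intervals of a dyadic partition and let the mesh tend to zero. In $L^2(dt\otimes d\bP)$ the left side tends to $|\bar Z|$ and the last term tends to zero.
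\end{proof}

\section{Continuity of the decoupling field}

In this section $[t_0,T]$ is regular, and all solutions are those given by the definition. The constants will not depend on $t_0$ or $K_*$.

\subsection{Boundedness and energy}

The next lemma is due to Bensoussan and Frehse \cite{BF}; see also \cite{XZ}. We include a short proof.

\begin{lem}\label{lem-Lyap}
Given $R,\Lambda\ge1$, there is a smooth even $h:\bR^n\to[0,\infty)$ with $h(0)=0$ such that, for $|y|\le R$ and every matrix $z$ with $n$ rows,
\[
\tr(z'D^2h(y)z)\ge\Lambda\Big(|z|^2+\sum_i|\partial_ih(y)|\,q_i(z)\Big).
\]
\end{lem}

\begin{proof}
We argue by induction on $n$. Let $g(y_2,\dots,y_n)$ have this property with constant $\Lambda^2+2\Lambda$, and take $g=0$ if $n=1$. Put $\gamma=\cosh(\alpha y_1)$ and $h=\exp(\gamma+g)-\exp(1)$. Let $\hat z$ be $z$ without its first row, let $\hat q_i$ be the corresponding quantities for $\hat z$, and put $w=\partial_1\gamma\,z^1+\sum_{i\ge2}\partial_ig\,z^i$. After division by $\exp(\gamma+g)$, the left side equals
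\[
\partial_1^2\gamma\,|z^1|^2+\tr(\hat z'D^2g\,\hat z)+|w|^2 .
\]
For the right side we use $q_i\le\hat q_i+|z^i||z^1|+|z^1|^2$ for $i\ge2$, together with
\[
|\partial_1\gamma||z^1||\hat z|\le|w||\hat z|+\sum_{i\ge2}|\partial_ig|\,\hat q_i .
\]
After the same division, the right side is at most
\[
|w|^2+(\Lambda^2+2\Lambda)|\hat z|^2+2\Lambda\sum_{i\ge2}|\partial_ig|\,\hat q_i+\Lambda\big(1+|\partial_1\gamma|+|Dg|^2+\sqrt n|Dg|\big)|z^1|^2 .
\]
Since $2\partial_1^2\gamma\ge\alpha^2+\alpha|\partial_1\gamma|$, it suffices to take $\alpha$ large.
\end{proof}

\begin{lem}\label{lem-energy}
There are constants $M$ and $C$, depending only on the data, such that every solution started at time $t$ has the following properties for $t\le s\le T$.

(i) $|Y_s|\le M$. In particular $|u|\le M$.

(ii) $E_s\int_s^T|Z|^2dv\le C$.

(iii) If $c$ is $\tilde\sF_s$-measurable and $|c|\le M$, then
\[
|Y_t-E_tc|^2\le C\,E_t|Y_s-c|+C\sqrt{s-t}.
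\]
\end{lem}

\begin{proof}
Under $(\cA3)$(a), $\exp(\lambda s)(1+|Y_s|^2)$ is a submartingale for large $\lambda$, which gives (i). Under (b), each process
\[
\exp\Big\{2L\Big(a_j'Y_s+L\int_t^s(1+|Y|)\,dv\Big)\Big\}
\]
is a bounded submartingale. So $y(s)=\|\sup_{v\ge s}|Y_v|\|_{L^\infty}$ satisfies $y(s)\le C+L\int_s^T(1+y)\,dv$, and Gronwall's lemma gives (i). We may take $M\ge L$.

Take $h$ from Lemma \ref{lem-Lyap} with $R=2M$ and $\Lambda=2L$. Then $|y|^2\le h(y)\le C|y|$ for $|y|\le2M$. Write $c_v=E_vc$, so that $dc_v=\gamma_v\,d\tilde W_v$. Apply the lemma separately to $\tilde Z-\gamma$ and to $\bar Z$. By $(\cA2)$, the drift of $h(Y_v-c_v)$ is at least
\[
|\tilde Z-\gamma|^2+|\bar Z|^2-C(1+|Z|).
\]
The choice $c=0$ gives (ii). Then $E_t\int_t^s(1+|Z|)\,dv\le C\sqrt{s-t}$, and (iii) follows.
\end{proof}

By (ii) and the growth of $b$, we also have
\begin{equation}\label{eq-X}
E_t\sup_{t\le v\le s}|X_v-X_t|^2\le C(s-t).
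\end{equation}

\subsection{A growth lemma}

We now show that if one solution has little energy on a time window, then it stays close to the spatial average of $u$ on that window.

\begin{lem}\label{lem-growth}
There is $\eps_0>0$, depending only on the data, for which the following holds. Let $t_0\le t<t+4\ell^2\le T$ and $|x-x_0|\le\ell$, and let $(X,Y,Z)$ be the solution started from $(t,x)$. Let $c^\ell_s$ be the average of $u(s,\cdot)$ over the ball $B_\ell(x_0)$, and put
\[
e=E_t\int_{t+\ell^2}^{t+4\ell^2}(1+|Z|^2)\,ds .
\]
Then for $0<\eps\le\eps_0$,
\[
\frac1{2\ell^2}\int_{t+2\ell^2}^{t+4\ell^2}E_t|Y_s-c^\ell_s|\,ds\le C\eps+C_\eps\,e^{1/4}\quad\text{a.s.},
\]
where $C_\eps$ depends only on $\eps$ and the data.
\end{lem}

\begin{proof}
Put $r=t+\ell^2$ and $r_1=t+4\ell^2$. Let $\tau$ be the first time $v\in[r,r_1]$ at which
\[
|X_v-X_r|+|Y_v-Y_r|\ge\eps\quad\text{or}\quad\int_r^v|b|^2\ge1,
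\]
and let $\tau=r_1$ if there is none. We have $|f|+|b|^2\le C(1+|Z|^2)$ and $\ell^2\le e\le C$. Therefore
\begin{equation}\label{eq-tau}
E_t\sup_{r\le v\le r_1}\big(|X_v-X_r|+|Y_v-Y_r|\big)\le Ce^{1/2},\qquad \bP_t(\tau<r_1)\le C\eps^{-1}e^{1/2}.
\end{equation}

\emph{Step 1. Splitting off a Wiener process.} Freeze the diffusion coefficient as $\sigma^0_v=\sigma(v,X_r,Y_r)$. Enlarge the space by an independent $d$-dimensional Wiener process $W^\circ$ started at time $r$, and let $\{\sG_v\}_{v\ge r}$ be the augmented filtration of $(W,W^\circ)$. The matrix $\Gamma=\sqrt\kappa\,((\bar\sigma^0)^+)'$ satisfies $\Gamma\Gamma'\le I$ and $\bar\sigma^0\Gamma'=\sqrt\kappa I$. Define
\[
\beta_v=\int_r^v\Gamma\,d\bar W+\int_r^v(I-\Gamma\Gamma')^{1/2}dW^\circ,\qquad N_v=X_r+\int_r^v\sigma^0\,dW-\sqrt\kappa\,\beta_v .
\]
Then $\beta$ is a Wiener process. The difference $\Xi=X-N$ satisfies
\begin{equation}\label{eq-Xi}
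d\Xi=b\,dv+\sqrt\kappa\,d\beta+(\sigma-\sigma^0)\,dW,\qquad \Xi_r=0,
\end{equation}
and $|\sigma-\sigma^0|\le L\eps$ before $\tau$.

Let $\sH$ be generated by $\sF_r$, $\tilde\sF_T$ and the path of $N$. Given $\sF_r\vee\tilde\sF_T$, the processes $\bar W-\bar W_r$, $W^\circ$, $\beta$ and $N$ are jointly Gaussian with independent increments, and $\beta$ is uncorrelated with $N$. So the increments of $\beta$ after time $v$ are independent of $\sG_v\vee\sH$. Thus $E[1_A\int\eta\,d\beta]=0$ for all $A\in\sH$ and all bounded $\{\sG_v\}$-predictable $\eta$. In other words,
\begin{equation}\label{eq-orth}
\text{for }A\in\sH,\text{ the martingale }\mu_v=\bP(A\,|\,\sG_v)\text{ satisfies }\langle\mu,\beta\rangle=0 .
\end{equation}

\emph{Step 2. A submartingale.} Fix $\lambda$ with $\frac d{d+1}\kappa<\lambda<\kappa$, and put
\[
k(\the,w)=\theta^{-(d+1)/2}\exp\Big(-\frac{|w|^2}{2\lambda\theta}\Big),\qquad\text{so that}\quad\int_{\bR^d}k(\theta,w)\,dw=C\theta^{-1/2}.
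\]
For a symmetric matrix $a$,
\[
-\partial_\theta k+\tfrac12\tr(aD^2k)=k\Big[\frac{d+1-\lambda^{-1}\tr a}{2\theta}+\frac{w'(a-\lambda I)w}{2\lambda^2\theta^2}\Big].
\]
Let $c_0=(\kappa-\lambda)/4$, and let $a$ be the covariance rate of $\Xi$. If $\eps_0$ is small, then before $\tau$ we have $\tr a\le(d+1)\lambda$ and $a\ge(\lambda+2c_0)I$. The expression above is then at least $c_0|Dk|^2/k$. We also require $L^2\eps_0^2\le c_0/2$.

Fix $s\in(r,r_1]$ and $y\in\bR^d$. Let $\mu$ be the martingale associated with the event
\[
A_{s,y}=\{|u(s,N_s+y)-Y_r|>2\eps\}\in\sH,
\]
and write $d\langle\mu\rangle=m^2dv$ with $m\ge0$. Consider
\[
S_v=\exp\Big(\frac1{2c_0}\int_r^v|b|^2\Big)\,k(s-v,y-\Xi_v)\,\mu_v^2 .
\]
By \eqref{eq-orth}, only the last term of \eqref{eq-Xi} is correlated with $\mu$. So before $\tau$ the drift of $S$, divided by the exponential factor, is at least
\[
\mu^2\Big(c_0\frac{|Dk|^2}k-|b||Dk|+\frac{|b|^2k}{2c_0}\Big)+km^2-2L\eps\,\mu m|Dk|
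\ \ge\ \Big(\frac{c_0}2-L^2\eps^2\Big)\mu^2\frac{|Dk|^2}k\ \ge0 .
\]
Hence, for $0<\delta<s-r$, $S$ is a bounded submartingale up to $\tau\wedge(s-\delta)$. Since $\mu^2\le\mu\le1$, we obtain
\begin{equation}\label{eq-sub}
\begin{aligned}
k(s-r,y)\,\bP_r(A_{s,y})^2\le{}&CE_r\big[k(s-\tau,y-\Xi_\tau)1_{\{\tau<s-\delta\}}\big]\\
&+CE_r\big[k(\delta,y-\Xi_{s-\delta})1_{A_{s,y}}1_{\{\tau\ge s-\delta\}}\big].
\end{aligned}
\end{equation}

\emph{Step 3. Integration over $(s,y)$.} Integrate \eqref{eq-sub} over $(r+\delta,r_1)\times\bR^d$. The first term on the right contributes at most $C\ell\,\bP_r(\tau<r_1)$, because $\theta^{-1/2}$ is integrable at zero.

For the second term, recall that $Y_s=u(s,N_s+\Xi_s)$. On $A_{s,y}\cap\{\tau\ge s-\delta\}$ we therefore have
\[
\eps<K_*|y-\Xi_s|+|Y_s-Y_{s-\delta}| .
\]
By Chebyshev's inequality, the second term contributes at most
\[
C\eps^{-2}\delta^{-1/2}\int_{r+\delta}^{r_1}E_r\Big[K_*^2\big(\delta+|\Xi_s-\Xi_{s-\delta}|^2\big)+|Y_s-Y_{s-\delta}|^2\Big]ds .
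\]
The It\^o processes $\Xi$ and $Y$ have coefficients in $\cL^2$, so the expectation of this quantity is $O(\delta^{1/2})$. It vanishes as $\delta\downarrow0$, and $K_*$ disappears with it. We are left with
\begin{equation}\label{eq-Landis}
\int_r^{r_1}\!\!\int_{\bR^d}k(s-r,y)\,\bP_r(A_{s,y})^2\,dy\,ds\le C\ell\,\bP_r(\tau<r_1).
\end{equation}

\emph{Step 4. Conclusion.} Let $R=1+\eps^{-1/2}$. For $s\in[r+\ell^2,r_1]$ and $|y|\le R\ell$ we have $k(s-r,y)\ge C_\eps^{-1}\ell^{-d-1}$. So \eqref{eq-Landis}, the Cauchy--Schwarz inequality and \eqref{eq-tau} give
\begin{equation}\label{eq-meas}
\ell^{-d-2}\int_{r+\ell^2}^{r_1}\int_{B_{R\ell}(0)}\bP_t(A_{s,y})\,dy\,ds\le C_\eps\,e^{1/4}.
\end{equation}
By \eqref{eq-X}, $E_t|N_s-x_0|^2\le C\ell^2$. Thus the event $F_s=\{|N_s-x_0|>(R-1)\ell\}$ has $\bP_t(F_s)\le C\eps$. Outside $F_s$ the ball $B_\ell(x_0)$ lies in $B_{R\ell}(N_s)$. Consequently
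\[
|Y_s-c_s^\ell|\le|Y_s-Y_r|+2\eps+2M1_{F_s}+C\ell^{-d}\int_{B_{R\ell}(0)}1_{A_{s,y}}\,dy .
\]
Take $E_t$, average over $s$, and use \eqref{eq-tau} and \eqref{eq-meas}.
\end{proof}

\subsection{The modulus of continuity}

\begin{prop}\label{prop-modulus}
There is a function $\varpi$, depending only on the data, with $\varpi(0+)=0$ and the following property. For each $t\in[t_0,T]$ and $\rho>0$, almost surely,
\[
|u(t,x_1)-u(t,x_2)|\le\varpi(\rho)\qquad\text{whenever }|x_1-x_2|\le\rho .
\]
\end{prop}

\begin{proof}
It suffices to treat fixed $x_1,x_2$ and $\rho\le1/16$. Let $(X^{(j)},Y^{(j)},Z^{(j)})$ start from $(t,x_j)$, $j=1,2$.

If $T-t\le4\rho$, apply Lemma \ref{lem-energy}(iii) to both solutions with $s=T$ and $c=G(x_1)$. With \eqref{eq-X}, this gives $|u(t,x_1)-u(t,x_2)|^2\le C\sqrt\rho$.

Otherwise let $\ell\in[\rho,\sqrt\rho]$ be a power of $1/2$, and take $x_0=x_1$ in Lemma \ref{lem-growth}. The average $c_s^\ell$ is $\tilde\sF_s$-measurable and is the same for both solutions. So Lemma \ref{lem-energy}(iii) gives
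\[
|u(t,x_1)-u(t,x_2)|^2\le C\sum_{j=1}^2E_t|Y^{(j)}_s-c^\ell_s|+C\ell,\qquad t+2\ell^2\le s\le t+4\ell^2 .
\]
Averaging over $s$ and using Lemma \ref{lem-growth}, we get
\[
|u(t,x_1)-u(t,x_2)|^2\le C\eps+C_\eps\,e_\ell^{1/4}+C\sqrt\rho,
\]
where $e_\ell$ is the sum of the energies $e$ of the two solutions.

The windows $(t+\ell^2,t+4\ell^2)$ are disjoint, so $\sum_\ell e_\ell\le C$ by Lemma \ref{lem-energy}(ii). There are at least $\frac14\log_2(1/\rho)$ admissible values of $\ell$. Choosing the best one for each $\omega$ yields
\[
|u(t,x_1)-u(t,x_2)|^2\le C\eps+C_\eps|\log\rho|^{-1/4}+C\sqrt\rho .
\]
The infimum of the right side over rational $\eps\in(0,\eps_0]$ tends to zero with $\rho$.
\end{proof}

\section{Solvability of \eqref{BSPDE} and \eqref{FBSDE}}

\subsection{The gradient estimate}

\begin{prop}\label{prop-Lip}
There is a constant $K\ge L$, depending only on the data, such that $K_*\le K$ on every regular interval.
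\end{prop}

\begin{proof}
Let $\eta\in(0,1)$ be small, to be chosen in terms of the data, and put $\delta=\eta^2/K_*^2$. Fix $t\in[t_0,T]$ and $x,v\in\bR^d$ with $|v|\le\eta\sqrt\delta$. Put $s=(t+\delta)\wedge T$. In this proof $\|\cdot\|=(E_t|\cdot|^2)^{1/2}$, and time integrals and suprema are over $[t,s]$.

\emph{Step 1. A shifted solution.} Put $\bar\sigma^0_r=\bar\sigma(r,x,u(r,x))$. If $t+\delta\le T$, let
\[
\theta_r=\delta^{-1}(\bar\sigma^0_r)^+v\,1_{[t,s]}(r),\qquad\text{so that}\quad\int\bar\sigma^0\theta\,dr=v .
\]
If $t+\delta>T$, let $\theta=0$. In both cases $\theta$ is $\tilde\sP$-measurable and $|\theta|\le C|v|/\delta$. By Girsanov's theorem, $W^*=(\tilde W,\bar W-\int_0^\cdot\theta\,dr)$ is a Wiener process under an equivalent probability.

Let $(X,Y,Z)$ start from $(t,x)$. The solution started from $(t,x+v)$ is a measurable functional of $W$; let $(X^*,Y^*,Z^*)$ be this functional evaluated at $W^*$. Since $\tilde W$ is unchanged, so are the coefficients and $u$. Hence $Y^*_r=u(r,X_r^*)$ and
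\[
dX^*=(b^*-\bar\sigma^*\theta)\,dr+\sigma^*dW,\qquad -dY^*=(f^*+\bar Z^*\theta)\,dr-Z^*dW,
\]
where a star on a coefficient means evaluation along $(X^*,Y^*,Z^*)$. By Lemma \ref{lem-Z}, $|\bar Z|$ and $|\bar Z^*|$ are at most $LK_*$. As $Y^*$ is bounded, It\^o's formula for $|Y^*|^2$ shows that $Z^*\in\cL^2$ under $\bP$.

\emph{Step 2. Stability.} Let $\Delta$ denote the starred quantity minus the unstarred one, and put
\[
D_1=\big\|\sup|\Delta X|\big\|,\qquad D_2=K_*^{-1}\Big\|\Big(\int|\Delta Z|^2\Big)^{1/2}\Big\| .
\]
We have $|\Delta Y|\le K_*|\Delta X|$, and $p\le CK_*$ in $(\cA2)$. Hence
\[
|\Delta\sigma|\le CK_*|\Delta X|,\qquad |\Delta b|+K_*^{-1}|\Delta f|\le C\big(K_*^2|\Delta X|+|\Delta Z|\big).
\]
Since $K_*\sqrt\delta=\eta$, it follows that
\begin{equation}\label{eq-err}
\Big\|\int|\Delta b|\Big\|+\Big\|\sup_r\Big|\int_t^r\Delta\sigma\,dW\Big|\Big\|+K_*^{-1}\Big\|\int|\Delta f|\Big\|\le C\eta(D_1+D_2).
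\end{equation}
The forward equation gives $D_1\le C|v|+C\eta(D_1+D_2)$. The backward equation, with $\int|\bar Z^*\theta|\le CK_*|v|$, gives $D_2\le C(D_1+|v|)+C\eta(D_1+D_2)$. So for small $\eta$,
\begin{equation}\label{eq-D}
D_1+D_2\le C|v| .
\end{equation}
We shall combine these bounds with the identity
\begin{equation}\label{eq-diff}
u(t,x+v)-u(t,x)=E_t\Big[\Delta Y_s+\int\Delta f+\int\bar Z^*\theta\Big].
\end{equation}
If $t+\delta>T$, then $\theta=0$ and $\|\Delta Y_s\|\le LD_1$. In this case
\begin{equation}\label{eq-end}
|u(t,x+v)-u(t,x)|\le C(1+\eta K_*)|v| .
\end{equation}

\emph{Step 3. The case $t+\delta\le T$.} The choice of $\theta$ cancels the initial difference:
\[
\Delta X_s=\int(\bar\sigma^0-\bar\sigma^*)\theta+\int\Delta b+\int\Delta\sigma\,dW .
\]
Here $|\bar\sigma^0-\bar\sigma^*|\le CK_*|X^*-x|$, and $\|\sup|X^*-x|\|\le C\sqrt\delta$ by \eqref{eq-X} and \eqref{eq-D}. Hence $\|\Delta X_s\|\le C\eta|v|$. The first two terms of \eqref{eq-diff} are therefore at most $C\eta K_*|v|$. We also have
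\[
\Big\|\int\Delta\bar Z\,\theta\Big\|\le CK_*D_2|v|\delta^{-1/2}\le C\eta K_*|v| .
\]

It remains to estimate $E_t\int\bar Z\theta$. Let $I=\int\theta'd\bar W$. Then $\|I\|\le CK_*|v|/\eta$ and $E[I\,|\,\sF_t\vee\tilde\sF_T]=0$. By the It\^o isometry,
\[
E_t\int\bar Z\theta=E_t\Big[I\Big(u(s,X_s)-u(s,x)+\int f\Big)\Big].
\]
Proposition \ref{prop-modulus} and \eqref{eq-X} give $\|u(s,X_s)-u(s,x)\|\le\varpi(\delta^{1/4})+C\delta^{1/4}$. Moreover $|f|\le C(K_*^2+|Z|)$, so $\|\int|f|\|\le C(\eta^2+\sqrt\delta)$. Altogether,
\begin{equation}\label{eq-int}
|u(t,x+v)-u(t,x)|\le CK_*\Big(\eta+\frac{\varpi(\delta^{1/4})+\delta^{1/4}}\eta\Big)|v| .
\end{equation}

\emph{Step 4. Conclusion.} A Lipschitz bound for small increments is a global one. So \eqref{eq-end} and \eqref{eq-int} give
\[
K_*\le C+CK_*\Big(\eta+\frac{\varpi(\delta^{1/4})+\delta^{1/4}}\eta\Big),\qquad\delta=\eta^2/K_*^2 .
\]
Fix $\eta$ with $C\eta\le1/4$. There is $K_0$, depending only on the data, such that $K_*\ge K_0$ implies $C(\varpi(\delta^{1/4})+\delta^{1/4})\le\eta/4$. Hence $K_*\le\max(K_0,2C)$.
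\end{proof}

\subsection{Existence and uniqueness for the FBSDE}

\begin{thm}\label{thm-FBSDE}
Let $(\cA1)$--$(\cA3)$ hold, with $T$ arbitrary. For every $t\in[0,T]$ and $\xi\in L^2(\sF_t)$, FBSDE \eqref{FBSDE} has exactly one solution with $\bar Z$ bounded. If $b$ and $f$ are Lipschitz in $(x,y,z)$, there is no other solution in $\cS^2\times\cS^2\times\cL^2$.

There is a $\tilde\sP\otimes$Borel measurable field $u$, independent of $(t,\xi)$, such that $Y_s=u(s,X_s)$ and
\[
|u|\le M,\qquad |u(s,x_1)-u(s,x_2)|\le K|x_1-x_2|,\qquad |\bar Z|\le LK .
\]
The constants $M$ and $K$ depend only on the data.
\end{thm}

\begin{proof}
We use the continuation method of \cite{Delarue}. Let $\pi_R$ be the projection onto the ball of radius $R$. Replacing $\bar z$ by $\pi_R\bar z$ in $b$ and $f$ gives a system with Lipschitz coefficients, which we call the $R$-system.

Take $R=2LK$, with $K$ from Proposition \ref{prop-Lip}, and let $\delta$ be given by Lemma \ref{lem-short} for the $R$-system and this $K$. Suppose that $[t_0,T]$ is regular, which is trivially so for $t_0=T$. Then $u(t_0,\cdot)$ is $K$-Lipschitz. Lemma \ref{lem-short} solves the $R$-system on $[(t_0-\delta)^+,t_0]$ with terminal function $u(t_0,\cdot)$, and the new decoupling field is bounded and $2K$-Lipschitz. By Lemma \ref{lem-Z}, $|\bar Z|\le R$, so the truncation is inactive. Concatenating solutions, we find that $[(t_0-\delta)^+,T]$ is regular. After finitely many steps $[0,T]$ is regular. The stated bounds follow from Lemmas \ref{lem-Z} and \ref{lem-energy} and Proposition \ref{prop-Lip}, after changing $u$ on a null set.

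Let $(\hat X,\hat Y,\hat Z)$ be any solution for which the $\bar W$-component of $\hat Z$ is bounded, say by $R_1\ge R$. This solution and all those just constructed solve the $R_1$-system. Choose a partition $(t_j)$ of $[t,T]$ fine enough for Lemma \ref{lem-short} to apply to that system. Suppose $\hat Y_{t_{j+1}}=u(t_{j+1},\hat X_{t_{j+1}})$. Comparing on $[t_j,t_{j+1}]$ with the solution from $(t_j,x)$ gives
\[
|\hat Y_{t_j}-u(t_j,x)|\le2K|\hat X_{t_j}-x|\qquad\text{for all rational }x .
\]
Hence $\hat Y_{t_j}=u(t_j,\hat X_{t_j})$, and by backward induction this holds for all $j$. Going forward, Lemma \ref{lem-short} shows that the two solutions from $(t,\xi)$ agree on each interval. If $b$ and $f$ are Lipschitz, the same argument needs no truncation.
\end{proof}

\begin{rmk}\label{rmk-weak}
The uniqueness argument remains valid if the second solution is adapted to a larger filtration for which $W$ is a Wiener process.
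\end{rmk}

\subsection{Existence and uniqueness for the BSPDE}

Let $\varrho(x)=(1+|x|^2)^{-d}$, and let $H^k$ be the $L^2$-Sobolev spaces on $\bR^d$. Denote by $\cV$ the class of $\tilde\sP\otimes$Borel measurable pairs $(w,\phi)$ with
\[
\varrho w\in\cS^2(L^2)\cap\cL^2(H^2),\qquad\varrho\phi\in\cL^2(H^1).
\]

\begin{defn}
A \emph{strong solution} of \eqref{BSPDE} is a pair $(u,\psi)\in\cV$, with $u$ and $Du$ bounded, for which the integrated equation holds in $L^2_{\rm loc}(\bR^d)$ for all $t$, a.s.
\end{defn}

\begin{thm}\label{thm-BSPDE}
Let $(\cA1)$--$(\cA3)$ hold, and assume also that $|b|\le L(1+|\bar z|)$. Then system \eqref{BSPDE} has a unique strong solution $(u,\psi)$, and $u$ is the field of Theorem \ref{thm-FBSDE}. For each $t$ and a.e.\ $x$, the solution of \eqref{FBSDE} started from $(t,x)$ satisfies $Z_s=\zeta(s,X_s)$.
\end{thm}

\begin{proof}
\emph{Existence.} Let $u$ be the field of Theorem \ref{thm-FBSDE}. The coefficient $\sigma_u(t,x)=\sigma(t,x,u(t,x))$ is bounded and Lipschitz in $x$. With $R=LK$, put
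\[
F_u(t,x,z)=f(t,x,u,\tilde z,\pi_R\bar z)+(\pi_R\bar z)\,\bar\sigma_u^+\,b(t,x,u,\tilde z,\pi_R\bar z).
\]
The additional bound on $b$ makes $F_u$ Lipschitz in $z$. Let $(w,\phi)\in\cV$ solve the semilinear system \eqref{eq-semi} with coefficients $(\sigma_u,F_u)$.

Let $(X,Y,Z)$ start from $(t,x)$. The process $\bar\sigma_u^+b$ is bounded along this solution, so $W^*=(\tilde W,\bar W+\int_t^{\cdot\vee t}\bar\sigma_u^+b\,ds)$ is a Wiener process under an equivalent probability. We have
\[
dX=\sigma_u(s,X)\,dW^*,\qquad -dY=F_u(s,X,Z)\,ds-Z\,dW^*,\qquad Y_T=G(X_T).
\]
By Lemma \ref{lem-IW}, for a.e.\ $x$ this BSDE has a solution in $L^{3/2}$ with initial value $w(t,x)$ and integrand $\zeta_w(s,X_s)$. The pair $(Y,Z)$ is square integrable under the new probability too, since $Y$ is bounded. Solutions of a Lipschitz BSDE are unique in $L^{3/2}$ \cite{BDHPS}. So $w=u$ and $Z_s=\zeta_w(s,X_s)$.

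In particular $|Dw\,\bar\sigma_u|\le LK$, so the truncation in $F_u$ is inactive. Since $Dw\,\bar\sigma_u\bar\sigma_u^+=Dw$, system \eqref{eq-semi} is exactly \eqref{BSPDE}.

\emph{Uniqueness.} Let $(w,\phi)$ be any strong solution. It solves \eqref{eq-semi} with coefficients $(\sigma_w,F_w)$, defined as above with a large enough $R$. Let $d\hat X=\sigma_w(s,\hat X)\,dW$ with $\hat X_t=x$. By Lemma \ref{lem-IW}, for a.e.\ $x$ the pair $(w,\zeta_w)(s,\hat X_s)$ solves the BSDE with driver $F_w$. Both $w$ and the $\bar W$-component of $\zeta_w$ are bounded. A bounded Girsanov shift of $\bar W$ restores the drift $b$, and it turns this triple into a square integrable solution of \eqref{FBSDE} driven by a new Wiener process with the same $\tilde W$. By Remark \ref{rmk-weak}, $w(t,x)=u(t,x)$. Finally, $\phi$ is determined by $w$ as the integrand of its martingale part.
\end{proof}

\subsection{A system of stochastic HJB equations}

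Consider $n$ players who control the state
\[
dX_s=\sum_{j=1}^n\alpha^j_s\,ds+\sigma(s,X_s)\,dW_s,\qquad X_0=x .
\]
The controls are bounded and predictable. The game is in the weak formulation, with the drift introduced by a Girsanov shift of $\bar W$. Player $i$ minimizes
\[
J^i(\alpha)=E^\alpha\Big[\int_0^T\Big(\tfrac12|\alpha^i_s|^2+g^i(s,X_s)\Big)ds+G^i(X_T)\Big].
\]
Let $\sigma$ and $G$ satisfy $(\cA1)$, and let $g$ be $\tilde\sP\otimes$Borel measurable, bounded and Lipschitz in $x$. The associated stochastic HJB system is
\begin{equation}\label{eq-Nash}
-du^i=\Big[\tr\Big(\tfrac12\sigma\sigma'D^2u^i+\tilde\sigma D\psi^i\Big)-\tfrac12|Du^i|^2-\sum_{j\ne i}Du^i\cdot Du^j+g^i\Big]dt-\psi^i\,d\tilde W_t,
\end{equation}
with $u^i(T)=G^i$. This is \eqref{BSPDE} with
\[
b=-\sum_j(\bar z^j\bar\sigma^+)',\qquad f^i=\tfrac12|\bar z^i\bar\sigma^+|^2+g^i .
\]
Assumption $(\cA2)$ holds, and $(\cA3)$(b) holds with multiples of the signed coordinate vectors. So \eqref{eq-Nash} has a unique strong solution by Theorem \ref{thm-BSPDE}.

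Put $\hat\alpha^i_s=-Du^i(s,X_s)'$, which is bounded by the gradient estimate. For a.e.\ $x$, Lemma \ref{lem-IW} and Girsanov's theorem give
\[
J^i\big(\alpha^i,(\hat\alpha^j)_{j\ne i}\big)=u^i(0,x)+\tfrac12E^\alpha\int_0^T|\alpha_s^i-\hat\alpha_s^i|^2ds .
\]
Thus $\hat\alpha$ is a Nash equilibrium in feedback form.

\section{Comment}

Nondegeneracy of $\sigma$ cannot replace that of $\bar\sigma$. Take $d=n=m_0=1$, $T=1$, $\tilde\sigma=1$ and $\bar\sigma=0$. With $g(y)=\max(-1,\min(y,1))$, put $b=g(y)$, $f=0$ and $G(x)=g(x-\tilde W_1)$. For every $c\in[-1,1]$, the triple $(\tilde W_s+cs,\,c,\,0)$ solves \eqref{FBSDE} from $(0,0)$, so uniqueness fails.

The triangular structure of $f$ enters only through Lemma \ref{lem-energy}. Any quadratic generator with an a priori bound and a Lyapunov function of the same kind can be treated in the same way.

Our results do not cover a diffusion coefficient that depends on $Z$ or on a control, since Lemma \ref{lem-growth} needs $\sigma$ to be nearly frozen when $X$ and $Y$ are. They also do not cover quadratic growth in $\tilde z$, which would include the general non-Markovian quadratic systems mentioned in the introduction.

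\appendix

\section{FBSDEs on short intervals}

The following result is standard; see \cite{Antonelli} and \cite[Section 1]{Delarue}. We indicate the proof in the form that we use.

\begin{lem}\label{lem-short}
Let $b,\sigma,f$ be $\tilde\sP\otimes$Borel measurable, $L_1$-Lipschitz in $(x,y,z)$, and bounded when $y=0$ and $z=0$. Let $g$ be $\tilde\sF_\tau\otimes$Borel measurable, bounded and $K$-Lipschitz, where $\tau$ is deterministic and $K\ge1$. There is $\delta>0$, depending only on $L_1$, $K$ and the dimensions, such that the following holds for \eqref{FBSDE} on $[t,\tau]$ with $Y_\tau=g(X_\tau)$, whenever $\tau-t\le\delta$.

(i) There is a solution for each $\xi\in L^2(\sF_t)$.

(ii) Two solutions, adapted to any filtration for which $W$ is a Wiener process, satisfy $|\Delta Y_t|\le2K|\Delta X_t|$. They coincide if $\Delta X_t=0$.

(iii) There is a bounded $\tilde\sP\otimes$Borel measurable field $u$, $2K$-Lipschitz in $x$, such that $Y_s=u(s,X_s)$ for every solution.
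\end{lem}

\begin{proof}
Let $D_1$ be the $\cS^2$ norm of $\Delta X$, and let $D_2$ be the $\cS^2\times\cL^2$ norm of $(\Delta Y,\Delta Z)$, both conditional on the past at time $t$. With $r=C\sqrt\delta(D_1+D_2)$ and $C$ depending on $L_1$ and $K$, the two equations give
\[
D_1\le|\Delta X_t|+r,\qquad D_2\le CD_1+r,\qquad|\Delta Y_t|\le KD_1+r .
\]
This proves (ii) for small $\delta$. The same estimates make the Picard map a contraction, which proves (i).

Let $u(t,x)$ be the value $Y_t$ of the solution from $(t,x)$. It is bounded because $g$ is bounded and $|f|\le C(1+|y|+|z|)$. The Picard iterates involve only $\tilde W$ and the increments of $\bar W$ after $t$, so $u(t,x)$ is $\tilde\sF_t$-measurable. By (ii), $u$ is $2K$-Lipschitz and $Y_s=u(s,X_s)$. Finally $u(t,x)-E_tu(s,x)\to0$ in $L^2$ as $s-t\downarrow0$. Together with the continuity of $Y$ and of the Brownian filtration, this shows that $u$ is continuous in probability. Hence it has a predictable version.
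\end{proof}

\section{Semilinear BSPDEs and the It\^o--Wentzell formula}

Here $\sigma=(\tilde\sigma,\bar\sigma)(t,x)$ and $G$ satisfy $(\cA1)$ for some constants. The function $F(t,x,z)$ is $\tilde\sP\otimes$Borel measurable and Lipschitz in $z$, with $F(t,x,0)$ bounded. Write $\zeta_w=(\phi+Dw\,\tilde\sigma,\,Dw\,\bar\sigma)$, and consider
\begin{equation}\label{eq-semi}
-dw^i=\Big[\tr\Big(\tfrac12\sigma\sigma'D^2w^i+\tilde\sigma D\phi^i\Big)+F^i(t,x,\zeta_w)\Big]dt-\phi^i\,d\tilde W_t,\qquad w(T)=G .
\end{equation}

This system has a solution in $\cV$. Indeed, Du and Meng \cite{DuMeng} show that the scalar equation with a given source $h\in\cL^2(L^2)$ in place of $F$, and with terminal value in $L^2(\Omega;H^1)$, has a unique solution in $(\cS^2(L^2)\cap\cL^2(H^2))\times\cL^2(H^1)$. For zero terminal value and large $\lambda$, It\^o's formula and an integration by parts give
\[
E\int_0^T\exp(\lambda t)\big(\|w\|_{H^1}^2+\|\phi\|_{L^2}^2\big)\,dt\le\frac C\lambda\,E\int_0^T\exp(\lambda t)\|h\|_{L^2}^2\,dt .
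\]
The pair $(\varrho w,\varrho\phi)$ must solve a system with the same principal part and with lower-order terms that are Lipschitz in $(\varrho w,D(\varrho w),\varrho\phi)$. Picard iteration therefore converges.

The next lemma is of the type proved by Yang and Tang \cite{YangTang}, and it uses the change of variables of \cite{BM}.

\begin{lem}\label{lem-IW}
Let $(w,\phi)\in\cV$ solve \eqref{eq-semi}, and let $dX^x=\sigma(s,X^x)\,dW$ with $X_t^x=x$. For a.e.\ $x$, the process $Z_s=\zeta_w(s,X_s^x)$ satisfies $E(\int_t^T|Z|^2ds)^{3/4}<\infty$, and
\[
Y_s=w(t,x)-\int_t^sF(r,X^x_r,Z_r)\,dr+\int_t^sZ_r\,dW_r
\]
satisfies $Y_T=G(X^x_T)$. If $w$ is uniformly Lipschitz in $x$, then $Y_s=w(s,X_s^x)$.
\end{lem}

\begin{proof}
We claim that for every measurable random field $h$ and every $R$,
\begin{equation}\label{eq-flow}
\int_{B_R(0)}E\Big(\int_t^T|h(s,X^x_s)|^2ds\Big)^{3/4}dx\le C_R\,\|\varrho h\|_{L^2(\Omega\times[t,T]\times\bR^d)}^{3/2}.
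\end{equation}
If $\sigma$ is smooth in $x$, then $x\mapsto X_s^x$ is a diffeomorphism. Its Jacobian $J_s$ solves a linear SDE whose coefficients are bounded in terms of the Lipschitz constant of $\sigma$. Hence $E\sup_s(J_s\varrho(X_s^x)^2)^{-3}$ is bounded on $B_R(0)$. H\"older's inequality with exponents $4$ and $4/3$, followed by a change of variables, gives \eqref{eq-flow}. For Lipschitz $\sigma$, mollification and Fatou's lemma give \eqref{eq-flow} when $h$ is continuous in $x$. The general case follows by density.

Now mollify $(w,\phi)$ in $x$ and apply the classical It\^o--Wentzell formula. The drift and diffusion terms converge to $-F(\cdot,\zeta_w)$ and $\zeta_w$ in $L^2$ with weight $\varrho^2$. By \eqref{eq-flow} and the Burkholder--Davis--Gundy inequality, the integrals converge uniformly in $s$, in $L^{3/2}(\Omega\times B_R(0))$. The initial values converge in $L^2(\Omega\times B_R(0))$, and the terminal values converge uniformly. If $w$ is uniformly Lipschitz, the mollified fields converge uniformly at every time.
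\end{proof}

\end{document}
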